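\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oH}{\overline{\mathcal H}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\ocY}{\overline{\mathcal Y}}
\newcommand{\ocZ}{\overline{\mathcal Z}}
\newcommand{\hGamma}{\widehat\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
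\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[\'Etale covers and Brauer characters]{\'Etale covers of curves in characteristic $p$ and a modular Frobenius--Mednykh formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the homomorphisms from the fundamental group of a smooth projective curve of genus $g$ in characteristic $p$ to a finite $p$-solvable group $G$. We prove that, for every curve, their number is at most $|G|\sum_\varphi\big(|G|^2/(\varphi(1)\Phi_\varphi(1))\big)^{g-1}$, where $\varphi$ runs over the irreducible Brauer characters of $G$ and $\Phi_\varphi$ is the corresponding projective indecomposable character. A general curve attains this bound as soon as $g$ exceeds an explicit constant depending on $G$. The equality cannot hold without a restriction on the genus.
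\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

The number of unramified Galois covers of a compact Riemann surface is given by the classical formula of Frobenius and Mednykh~\cite{Med78}: if $\Gamma$ is the fundamental group of a surface of genus~$g$ and $G$ is a finite group, then
\begin{equation}\label{eq:classical}
|\Hom(\Gamma,G)|=|G|\sum_{\chi\in\Irr(G)}\left(\frac{|G|^2}{\chi(1)^2}\right)^{g-1}.
\end{equation}
Let now $X$ be a smooth projective curve of genus $g$ over an algebraically closed field of characteristic $p>0$. By Grothendieck's specialization theorem~\cite{SGA1}, the same formula computes $|\Hom(\pi_1(X),G)|$ when $p$ does not divide $|G|$. For the other groups it is only an upper bound. It is a long-standing problem to find the finite quotients of $\pi_1(X)$ and the number of covers realizing each of them. In every genus $g\ge 2$ the problem is open even for the generic curve. We refer to~\cite{PS11,HOPS18} for surveys of the subject.

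\medskip

The case of $p$-groups goes back to Shafarevich~\cite{Sha47}. Katsurada~\cite{Kat79} and Nakajima~\cite{Nak83} studied $p$-covers of cyclic covers by means of generalized Hasse--Witt invariants. Pacheco and Stevenson~\cite{PS00} characterized the quotients of $\pi_1(X)$ with a normal Sylow $p$-subgroup, and Borne~\cite{Bor04} treated arbitrary embedding problems whose kernel is a $p$-group. These results express the answer through the Hasse--Witt invariants of intermediate covers, which remain to be computed. For the generic curve the invariants are maximal if the intermediate cover is abelian~\cite{Nak83,Zha92}. On the other hand, Raynaud~\cite{Ray00} showed that every curve of genus at least~$2$ has a non-ordinary \'etale Galois cover of degree prime to $p$. To our knowledge, no counterpart of~\eqref{eq:classical} covering all solvable groups has been available.

\medskip

In this paper we obtain such a formula for all $p$-solvable groups. Its right-hand side is
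\begin{equation}\label{eq:nu}
\nu_g(G):=|G|\sum_{\varphi\in\IBr(G)}\left(\frac{|G|^2}{\varphi(1)\,\Phi_\varphi(1)}\right)^{g-1},
\end{equation}
where $\varphi(1)$ is the dimension of a simple $\overline{\mbF}_pG$-module and $\Phi_\varphi(1)$ is the dimension of its projective cover.

\medskip

We begin with the inequality $|\Hom(\pi_1(X),G)|\le\nu_g(G)$, which holds for every curve of positive genus. In Section~\ref{section:curves} we isolate the two properties of $\pi_1(X)$, as a quotient of the profinite completion of $\Gamma$, that are needed for it. In Section~\ref{section:groups} we show that any quotient with these properties is dominated by one whose Hasse--Witt invariants are all maximal, and that such a quotient has exactly $\nu_g(G)$ homomorphisms to $G$. For $g\ge 2$ this larger group does not come from a curve. Both arguments use a twisted version of a formula of Turaev~\cite{Tur09} for the number of lifts of a homomorphism defined on $\Gamma$.

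\medskip

Section~\ref{section:general} contains the main result, Theorem~\ref{theorem:main}: the bound is attained by a general curve once the genus exceeds an explicit constant depending on $G$. The difference between the two sides is caused by holomorphic differentials on covers of $X$ that are locally exact. We show by a residue computation that attaching a handle to a cover removes such a differential, and then that every family of $p$-solvable covers of large genus is obtained by attaching handles. The latter statement is an analog in characteristic $p$ of a stabilization result for surfaces~\cite{Liv85,DT06}.

\medskip

We do not treat groups that have a nonabelian composition factor of order divisible by $p$, and we do not claim that our bound on the genus is optimal. Raynaud's theorem shows that the condition on the genus cannot be dropped, see Remark~\ref{remark:Raynaud}.

\bigskip

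\noindent{\bf Notation and conventions.}
\begin{itemize}
\item Unless stated otherwise, curves are connected and projective over an algebraically closed field $k$ of characteristic $p>0$. The case $p=2$ is allowed. A property holds for a \emph{general} curve if it holds on a dense open substack of $\cM_g$.

\medskip

\item For $g\ge 1$, let $\Gamma:=\langle a_1,b_1,\ldots,a_g,b_g\mid\prod_i[a_i,b_i]\rangle$, where $[a,b]:=aba^{-1}b^{-1}$, and let $\hGamma$ be its profinite completion. Homomorphisms and cocycles of profinite groups are continuous.

\medskip

\item For a positive rational number $x$ we write $x=x_px_{p'}$, where $x_p$ is a power of $p$ and $x_{p'}$ is prime to $p$. A \emph{$p'$-group} is a finite group of order prime to $p$.

\medskip

\item A finite group is \emph{$p$-solvable} if it has a series of normal subgroups whose factors are $p$-groups and $p'$-groups. Its \emph{$p$-length} is the smallest number of $p$-groups in such a series. Solvable groups are $p$-solvable for every $p$.
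\end{itemize}

\bigskip

\section{Fundamental groups of curves and locally exact differentials}\label{section:curves}

The facts in this section are classical (see, e.g.,~\cite{SGA1,Nak83,Bor04}). We put them in the form needed later and include the short proofs.

\subsection{Local systems of $\mbF_p$-vector spaces}

Let $\Pi$ be a topologically finitely generated profinite group. By a \emph{$\Pi$-module} we mean a finite dimensional $\mbF_p$-vector space $V$ with a continuous action of $\Pi$. The group of $1$-cocycles has order
\begin{equation}\label{eq:cocycles}
|Z^1(\Pi,V)|=|V|\,\frac{|H^1(\Pi,V)|}{|H^0(\Pi,V)|}.
\end{equation}

Let $P$ be a normal $p$-subgroup of a finite group $G$. Choose a chief series of $G$ passing through~$P$, and let $V_1,\ldots,V_r$ be its factors below $P$. A normal $p$-subgroup acts trivially on every simple module in characteristic $p$, so the $V_i$ are $G/P$-modules. Suppose that $H^2(\Pi,V)=0$ for all $\Pi$-modules $V$. Lifting through one factor at a time, we see that a homomorphism $\Pi\to G/P$ has exactly
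\begin{equation}\label{eq:p-lifts}
\prod_{i=1}^r|Z^1(\Pi,V_i)|
\end{equation}
lifts to $G$.

\medskip

For a nodal curve $Y$, denote by $B(Y)$ the kernel of the Cartier operator $C$ on $H^0(Y,\omega_Y)$. A differential killed by $C$ has no residues. Hence $B(Y)$ is the space of locally exact holomorphic differentials on the normalization of $Y$.

\begin{definition}
If a finite group $G$ acts on $Y$ and $V$ is a finite dimensional $kG$-module, let
$$
B(Y,V):=\Hom_G(V,B(Y)),\qquad a(Y,V):=\dim_kB(Y,V).
$$
For an $\mbF_pG$-module $V$ we put $a(Y,V):=a(Y,V\otimes k)$.
\end{definition}

We regard the elements of $B(Y,V)$ as equivariant differentials with values in $V^\vee$. The functor $B(Y,-)$ is left exact, so $a(Y,V)$ vanishes whenever it vanishes for all composition factors of $V$.

\begin{lemma}\label{lemma:Artin-Schreier}
Let $X$ be a nodal curve of arithmetic genus $g$, let $\Pi:=\pi_1(X)$, and let $Y\to X$ be a connected \'etale Galois cover with group $G$. For any finite dimensional $\mbF_pG$-module $V$ we have
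$$
H^2(\Pi,V)=0,\qquad |Z^1(\Pi,V)|\le|V|^g,
$$
and the inequality is an equality if and only if $a(Y,V)=0$.
\end{lemma}
\begin{proof}
Let $\cV$ be the local system on $X$ associated with $V$, and let $\cE:=\cV\otimes_{\mbF_p}\cO_X$. The Frobenius of $\cO_X$ induces a $p$-linear endomorphism $F$ of $\cE$, and
$$
0\longrightarrow\cV\longrightarrow\cE\xrightarrow{F-1}\cE\longrightarrow 0
$$
is an exact sequence of \'etale sheaves. Since $k$ is algebraically closed, $F-1$ is surjective on the spaces $H^i(X,\cE)$, and so $H^i(X,\cV)=H^i(X,\cE)^{F=1}$. In particular $H^2(X,\cV)$ vanishes, and so does its subgroup $H^2(\Pi,V)$. Moreover, by the Riemann--Roch theorem,
$$
\dim_{\mbF_p}H^1(\Pi,V)\le h^1(X,\cE)=(g-1)\dim V+\dim V^G,
$$
with equality if and only if $F$ is bijective on $H^1(X,\cE)$. The Serre dual of this space is $\Hom_G(V,H^0(Y,\omega_Y))$, and the dual of $F$ is the Cartier operator. It remains to apply~\eqref{eq:cocycles}.
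\end{proof}

\subsection{Quotients of the surface group}

If $\Pi$ is a quotient of $\hGamma$ and $G$ is a finite group, we regard $\Hom(\Pi,G)$ as a subset of $\Hom(\Gamma,G)$.

\begin{definition}\label{definition:curve type}
A profinite quotient $\Pi$ of $\hGamma$ is \emph{of curve type} if the following conditions hold.
\begin{itemize}
\item[(i)] If $N$ is a normal $p'$-subgroup of a finite group $G$, then every homomorphism $\Gamma\to G$ lifting an element of $\Hom(\Pi,G/N)$ belongs to $\Hom(\Pi,G)$.

\smallskip

\item[(ii)] For every $\Pi$-module $V$ we have $H^2(\Pi,V)=0$ and $|Z^1(\Pi,V)|\le|V|^g$.
\end{itemize}
A quotient of curve type is \emph{ordinary} if $|Z^1(\Pi,V)|=|V|^g$ for all $V$. Given a finite group $G$, it is \emph{$G$-ordinary} if this equality holds whenever $V$ is a $p$-group which is a minimal normal subgroup of a subquotient $G_1$ of $G$, and $\Pi$ acts on $V$ through a homomorphism $\Pi\to G_1/V$.
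\end{definition}

\begin{proposition}\label{proposition:curve type}
The fundamental group of a smooth curve $X$ of genus $g\ge 1$ is a quotient of $\hGamma$ of curve type.
\end{proposition}
\begin{proof}
A lift of $X$ to characteristic zero gives a surjection $\hGamma\to\pi_1(X)$. It induces an isomorphism between the maximal prime-to-$p$ quotients of any open subgroup of $\pi_1(X)$ and of its preimage~\cite[Expos\'e~X]{SGA1}. Applying this to the kernel of a homomorphism $\pi_1(X)\to G/N$, we obtain~(i). Condition~(ii) follows from Lemma~\ref{lemma:Artin-Schreier}.
\end{proof}

\bigskip

\section{Ordinary quotients of the surface group}\label{section:groups}

This section is purely group-theoretic. We fix $g\ge 1$.

\subsection{A twisted count of lifts}

Let $K:=\overline{\mbQ}_p$, let $R\subset K$ be the valuation ring, and let $\mbF:=\overline{\mbF}_p$ be its residue field. Denote by $\mu_{p'}$ and $\mu_{p^\infty}$ the groups of roots of unity in $K$ whose orders are prime to $p$ and powers of $p$, respectively. Let $\mu$ be one of these two groups.

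\medskip

A normalized $2$-cocycle $\alpha$ on a finite group $G$ with values in $\mu$ defines the twisted group algebras $K^\alpha G$, $R^\alpha G$ and $\mbF^\alpha G$, with basis $\{u_x\}_{x\in G}$ and product $u_xu_y=\alpha(x,y)u_{xy}$. For $\rho\colon\Gamma\to G$ put
$$
\eps_\alpha(\rho):=\prod_{i=1}^g\big[u_{\rho(a_i)},u_{\rho(b_i)}\big]\in\mu.
$$
The map $\alpha\mapsto\eps_\alpha(\rho)$ is a character of $H^2(G,\mu)$, and it is compatible with pull-backs of cocycles. We have $\eps_\alpha(\rho)=1$ if and only if $\rho$ lifts to the central extension defined by $\alpha$.

\medskip

Let $N$ be a normal subgroup of $G$ and $Q:=G/N$. The group $Q$ acts on the set $\Theta$ of isomorphism classes of simple $K^\alpha N$-modules. For $\theta\in\Theta$, denote by $Q_\theta$ its stabilizer and by $d_\theta$ its dimension, which divides $|N|$. Part~1 of the next lemma is due to Turaev when $\alpha$ is trivial~\cite[Theorem~1.1]{Tur09} and when $Q$ is trivial~\cite{Tur07}. Part~2 is a form of Clifford theory.

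\begin{lemma}\label{lemma:lifts}
Suppose that either $\mu=\mu_{p'}$ and $N$ is a $p'$-group, or $\mu=\mu_{p^\infty}$ and $N$ is a $p$-group. Then there exist cocycles $\alpha_\theta$ on the groups $Q_\theta$, with values in $\mu$, having the following properties.
\begin{enumerate}[ 1.]
\item For any $\rho\colon\Gamma\to Q$ we have
\begin{equation}\label{eq:lifts}
\sum_{\rho'}\eps_\alpha(\rho')=|N|\sum_{\substack{\theta\in\Theta\\ \rho(\Gamma)\subset Q_\theta}}\left(\frac{|N|}{d_\theta}\right)^{2g-2}\eps_{\alpha_\theta}(\rho),
\end{equation}
where $\rho'$ runs over the lifts of $\rho$ to $G$.

\medskip

\item If $\mu=\mu_{p'}$, then the simple $\mbF^\alpha G$-modules are partitioned into classes indexed by the $Q$-orbits in $\Theta$. For every $\theta$, the modules $M$ in the class of the orbit of $\theta$ correspond bijectively to the simple $\mbF^{\alpha_\theta}Q_\theta$-modules $M'$, and
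$$
\frac{|G|}{\dim M}=\frac{|N|}{d_\theta}\cdot\frac{|Q_\theta|}{\dim M'}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $A:=K^\alpha G=\bigoplus_{q\in Q}A_q$ is graded by $Q$, and $A_1=\bigoplus_\theta e_\theta A_1$, where the $e_\theta$ are the primitive central idempotents of $A_1$ and $e_\theta A_1=\End_K(\theta)$. Fix $\theta$. For each $q\in Q_\theta$ choose a representative $x_q\in G$, with $x_1=1$. Conjugation by $u_{x_q}$ acts on $e_\theta A_1$ as conjugation by some $T_q\in e_\theta A_1$ of determinant~$1$, and we take $T_1=e_\theta$. The element $v_q:=T_q^{-1}u_{x_q}$ is invertible in $e_\theta Ae_\theta$ and spans the centralizer of $A_1$ in $e_\theta A_q$. For $q\notin Q_\theta$ this centralizer is zero.

Define $\alpha_\theta$ by $v_qv_{q'}=\alpha_\theta(q,q')v_{qq'}$. Then $\alpha_\theta(q,q')T_qT_{q'}=c\,u_nT_{qq'}$ for some $c\in\mu$ and $n\in N$. Our assumption implies that $\mu$ is closed under extracting roots of degree dividing $|N|$. Since $u_n^{|N|}\in\mu$, taking determinants gives $\alpha_\theta(q,q')\in\mu$.

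\medskip

{\it 1}. For two cosets $q,q'\in Q$ let $D(q,q'):=\sum_{x\in q,\,y\in q'}[u_x,u_y]$. The operator $z\mapsto|N|^{-1}\sum_{n\in N}u_nzu_n^{-1}$ projects $A$ onto the centralizer of $A_1$. For $y\in q'$, it kills $e_\theta u_y$ if $q'\notin Q_\theta$. If $q'\in Q_\theta$, we write $e_\theta u_y=T(y)v_{q'}$ with $T(y)\in e_\theta A_1$, and the projection of this element is $d_\theta^{-1}\tr(T(y))v_{q'}$. The Fourier inversion formula $\sum_n\tr(u_nT)u_n^{-1}=(|N|/d_\theta)T$, valid for $T\in e_\theta A_1$, gives
$$
\sum_{y\in q'}\tr(T(y))\,u_y^{-1}=\frac{|N|}{d_\theta}\,v_{q'}^{-1}.
$$
Therefore, for any fixed $x\in q$,
$$
D(q,q')=\sum_{\theta\,:\,q'\in Q_\theta}\left(\frac{|N|}{d_\theta}\right)^2u_xv_{q'}u_x^{-1}v_{q'}^{-1}=\sum_{\theta\,:\,q,q'\in Q_\theta}\left(\frac{|N|}{d_\theta}\right)^2[v_q,v_{q'}],
$$
where in each summand the elements $v_q,v_{q'}$ are those attached to $\theta$. The terms with $q\notin Q_\theta$ have disappeared because distinct idempotents are orthogonal.

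The left-hand side of~\eqref{eq:lifts} is the coefficient of $u_1$ in
$$
\prod_{i=1}^gD(\rho(a_i),\rho(b_i))=\sum_{\theta\,:\,\rho(\Gamma)\subset Q_\theta}\left(\frac{|N|}{d_\theta}\right)^{2g}\eps_{\alpha_\theta}(\rho)\,e_\theta,
$$
and the coefficient of $u_1$ in $e_\theta$ is $d_\theta^2/|N|$.

\medskip

{\it 2}. Since $|N|$ is invertible in the strictly henselian ring $R$, the algebra $R^\alpha N$ is a product of matrix algebras over $R$. Hence $e_\theta\in R^\alpha N$, and the $T_q$ can be chosen invertible in $e_\theta R^\alpha N$. It follows that $e_\theta(R^\alpha G)e_\theta\cong\Mat_{d_\theta}(R^{\alpha_\theta}Q_\theta)$. The sum of the $[Q:Q_\theta]$ conjugates of $e_\theta$ is central in $R^\alpha G$, and the direct factor that it cuts out is the algebra of matrices of size $[Q:Q_\theta]d_\theta$ over $R^{\alpha_\theta}Q_\theta$. We conclude by reducing modulo the maximal ideal of $R$.
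\end{proof}

\subsection{Ordinary quotients and Brauer characters}

Recall that $\nu_g(G)$ was defined in~\eqref{eq:nu}.

\begin{theorem}\label{theorem:count}
Let $G$ be a $p$-solvable group and $\Pi$ a $G$-ordinary quotient of $\hGamma$. Then $|\Hom(\Pi,G)|=\nu_g(G)$.
\end{theorem}
\begin{proof}
Consider the multiplicative function $\delta(x):=x\,x_{p'}$ on positive rational numbers. Fong's dimension formula for $p$-solvable groups~\cite[Chapter~10]{Nav98} states that $\Phi_\varphi(1)=|G|_p\,\varphi(1)_{p'}$. It gives
\begin{equation}\label{eq:Fong}
\frac{|G|^2}{\varphi(1)\Phi_\varphi(1)}=\delta\left(\frac{|G|}{\varphi(1)}\right).
\end{equation}
Thus the theorem is the case $\alpha=1$ of the identity
\begin{equation}\label{eq:twisted count}
\Sigma(G,\alpha):=\frac{1}{|G|}\sum_{\rho\in\Hom(\Pi,G)}\eps_\alpha(\rho)=\sum_M\delta\left(\frac{|G|}{\dim M}\right)^{g-1},
\end{equation}
where $\alpha$ has values in $\mu_{p'}$ and $M$ runs over the simple $\mbF^\alpha G$-modules. We prove~\eqref{eq:twisted count} by induction on $|G|$, noting that $\Pi$ is $G_1$-ordinary for every subquotient $G_1$ of $G$. For the trivial group both sides are equal to $1$. Otherwise, let $N$ be a minimal normal subgroup of $G$ and $Q:=G/N$.

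\medskip

{\it \underline{Case 1: $N$ is a $p'$-group}}. By condition~(i) of Definition~\ref{definition:curve type}, the set $\Hom(\Pi,G)$ consists of all the lifts of the elements of $\Hom(\Pi,Q)$. Summing~\eqref{eq:lifts} over $\rho\in\Hom(\Pi,Q)$, we obtain
$$
\Sigma(G,\alpha)=\sum_{\theta\in\Theta}\frac{1}{[Q:Q_\theta]}\,\delta\left(\frac{|N|}{d_\theta}\right)^{g-1}\Sigma(Q_\theta,\alpha_\theta).
$$
Now~\eqref{eq:twisted count} follows from the induction hypothesis and Part~2 of Lemma~\ref{lemma:lifts}.

\medskip

{\it \underline{Case 2: $N$ is a $p$-group}}. The inflation $H^2(Q,\mu_{p'})\to H^2(G,\mu_{p'})$ is bijective, so we can assume that $\alpha$ is pulled back from $Q$. Since $\Pi$ is $G$-ordinary, every homomorphism $\Pi\to Q$ has $|N|^g$ lifts by~\eqref{eq:p-lifts}. Hence $\Sigma(G,\alpha)=|N|^{g-1}\Sigma(Q,\alpha)$. The elements $u_n$, $n\in N$, form a $p$-group normalized by all the $u_x$, so they act trivially on simple $\mbF^\alpha G$-modules. Thus $\mbF^\alpha G$ and $\mbF^\alpha Q$ have the same simple modules. As $\delta(|N|)=|N|$, the induction hypothesis gives~\eqref{eq:twisted count}.
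\end{proof}

\begin{example}\label{example:S4}
Let $G=S_4$. For $p=2$ the simple modules have dimensions $1,2$ and both projective covers have dimension $8$. For $p=3$ the dimensions are $1,1,3,3$ and all projective covers have dimension $3$. Therefore
$$
\nu_g(S_4)=
\begin{cases}
24\,(72^{g-1}+36^{g-1}),&\text{if $p=2$},\\
48\,(192^{g-1}+64^{g-1}),&\text{if $p=3$}.
\end{cases}
$$
For $g=2$ these numbers are $2592$ and $12288$, while~\eqref{eq:classical} gives $34176$.
\end{example}

\subsection{Existence of ordinary quotients}

\begin{theorem}\label{theorem:hull}
For every quotient $\Pi$ of $\hGamma$ of curve type, the projection $\hGamma\to\Pi$ factors through an ordinary quotient of $\hGamma$.
\end{theorem}

The ordinary quotient will be a maximal element of the following class.

\begin{definition}
A profinite quotient $\Pi$ of $\hGamma$ is \emph{permissible} if
\begin{itemize}
\item[(a)] $\eps_\alpha(\rho)=1$ for every finite quotient $U$ of $\Pi$ and every $\alpha\in H^2(U,\mu_{p^\infty})$, where $\rho\colon\Gamma\to U$ is the projection;

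\smallskip

\item[(b)] $|Z^1(\Pi,V)|\le|V|^g$ for every simple $\Pi$-module $V$.
\end{itemize}
\end{definition}

Both conditions pass to quotients, and they can be checked on a cofinal family of finite quotients. A quotient of curve type is permissible. Indeed, by~\eqref{eq:p-lifts} the map $\rho$ lifts to every extension of $U$ by a finite $p$-group, which gives~(a).

\begin{lemma}\label{lemma:many lifts}
Let $\rho\colon\Gamma\to U$ be a finite permissible quotient, and let $E$ be an extension of $U$ by a simple $U$-module $V$. Then at least $|V|^g$ lifts $\rho'\colon\Gamma\to E$ of $\rho$ satisfy $\eps_\alpha(\rho')=1$ for all $\alpha\in H^2(E,\mu_{p^\infty})$.
\end{lemma}
\begin{proof}
By the orthogonality of characters, the number of such lifts is the average of the sums $\sigma(\alpha):=\sum_{\rho'}\eps_\alpha(\rho')$ over the finite group $\cA:=H^2(E,\mu_{p^\infty})$. Lemma~\ref{lemma:lifts} and condition~(a) give
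$$
\sigma(\alpha)=|V|\sum_\theta\left(\frac{|V|}{d_\theta}\right)^{2g-2},
$$
where $\theta$ runs over the simple $K^\alpha V$-modules fixed by $U$. In particular, $\sigma(\alpha)$ is a nonnegative integer.

The class of the restriction of $\alpha$ to $V$ is determined by its commutator pairing. This is a $U$-invariant alternating form on a simple module, so it is either trivial or nondegenerate. In the second case $K^\alpha V$ is a matrix algebra, there is a single $\theta$ with $d_\theta^2=|V|$, and $\sigma(\alpha)=|V|^g$.

It is therefore enough to show that the average of $\sigma$ over the subgroup $\cA_0\subset\cA$ of classes with trivial restriction to $V$ is at least $|V|^g$. Let $\cA_1\subset\cA_0$ be the image of $H^2(U,\mu_{p^\infty})$. By the Hochschild--Serre spectral sequence, $\cA_0/\cA_1$ embeds into $H^1(U,V^\vee)$. For $\alpha\in\cA_1$ the modules $\theta$ are the $U$-invariant characters of $V$, so that $\sigma(\alpha)=|V|^{2g-1}|H^0(U,V^\vee)|$. Hence the average over $\cA_0$ is at least
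$$
|V|^{2g-1}\,\frac{|H^0(U,V^\vee)|}{|H^1(U,V^\vee)|}=\frac{|V|^{2g}}{|Z^1(U,V^\vee)|}\ge|V|^g,
$$
where we have used~\eqref{eq:cocycles} and condition~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:hull}]
Consider the closed normal subgroups $L$ of $\hGamma$ that are contained in the kernel of $\hGamma\to\Pi$ and for which $\hGamma/L$ is permissible. By compactness, an open subgroup containing the intersection of a chain of such subgroups contains a member of the chain. So the intersection again has a permissible quotient, and Zorn's lemma provides a minimal $L$. Let us show that $\Pi':=\hGamma/L$ is ordinary.

\medskip

We first check condition~(i). Let $\rho\colon\hGamma\to G$ lift an element of $\Hom(\Pi',G/N)$, where $N$ is a $p'$-group, and put $L':=L\cap\ker\rho$. Any finite quotient $U'$ of $\hGamma/L'$ is an extension of a quotient $U$ of $\Pi'$ by a $p'$-group $N'$. The inflation $H^2(U,\mu_{p^\infty})\to H^2(U',\mu_{p^\infty})$ is bijective, so $U'$ satisfies~(a). Let $V$ be a simple $U'$-module. If $N'$ acts trivially, then $Z^1(U',V)=Z^1(U,V)$. Otherwise $V^{N'}=0$, so that $H^1(U',V)=0$ and $|Z^1(U',V)|=|V|$. Thus $U'$ satisfies~(b). By minimality $L'=L$, which means that $\rho\in\Hom(\Pi',G)$.

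\medskip

Next we prove that
\begin{equation}\label{eq:ordinary}
H^2(\Pi',V)=0,\qquad|Z^1(\Pi',V)|=|V|^g
\end{equation}
for every simple module $V$. If this fails, then there is an extension $E$ of $\Pi'$ by $V$ with fewer than $|V|^g$ splittings: either a nonsplit one, or the semidirect product when $|Z^1(\Pi',V)|<|V|^g$. For a cofinal family of finite quotients $U$ of $\Pi'$, the group $E$ is the pull-back of an extension $E_U$ of $U$ by $V$, and $E=\varprojlim E_U$. The lifts of $\Gamma\to\Pi'$ to $E$ form a finite set, which is identified with the set of lifts of $\Gamma\to U$ to $E_U$. The subsets singled out by Lemma~\ref{lemma:many lifts} decrease as $U$ grows, so their intersection has at least $|V|^g$ elements. Since $V$ is simple, a lift whose image is not dense in $E$ comes from a splitting. Hence the intersection contains a lift with dense image. It makes $E$ a quotient of $\hGamma$ satisfying~(a).

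Let $W$ be a simple $E$-module. The subgroup $V$ acts trivially on it, and the sequence
$$
0\longrightarrow Z^1(\Pi',W)\longrightarrow Z^1(E,W)\longrightarrow\Hom_{\Pi'}(V,W)
$$
is exact. If the last map is zero, then $|Z^1(E,W)|\le|W|^g$. If some cocycle has a nonzero restriction to $V$, then $W\cong V$ and the zero set of the cocycle is a complement to $V$. In this case $E$ is split, and so $|Z^1(\Pi',V)|<|V|^g$. Both sides of this inequality are powers of the cardinality $\kappa$ of the field $\End_{\Pi'}(V)$, whence
$$
|Z^1(E,V)|\le\kappa\,|Z^1(\Pi',V)|\le|V|^g.
$$
So $E$ is permissible, which contradicts the minimality of $L$.

\medskip

Finally, \eqref{eq:ordinary} extends to all modules by induction on the length, because the functor $Z^1(\Pi',-)$ is exact once $H^2(\Pi',-)$ vanishes.
\end{proof}

\bigskip

\section{Covers of a general curve and the modular Frobenius--Mednykh formula}\label{section:general}

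We now return to curves. The order of $G$ may be divisible by $p$, so the moduli stacks below are not proper in general, and the existence of each degeneration that we use has to be proved.

\subsection{Admissible covers}

\begin{definition}
An \emph{admissible $G$-curve} is a stable curve $Y$ with an action of $G$ which is free on the smooth locus, and such that the stabilizer of each node has order prime to $p$, preserves the two branches, and acts on their tangent lines by mutually inverse characters. The stable curve $X:=Y/G$ is called the \emph{base}. A node of $X$ is \emph{unramified} if the nodes above it have trivial stabilizers.
\end{definition}

For $g\ge 2$, denote by $\oH_g(G)$ the stack over $k$ of admissible $G$-curves with base of genus $g$, and by $\cH_g(G)$ the open substack of smooth ones. For $n\ge 1$, let $\cT_n(G)$ be the stack of connected admissible $G$-covers of stable one-pointed curves of genus $n$, where ramification over the marked point is allowed and a point above it is chosen.

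\begin{proposition}[\cite{Wew99,ACV03}]\label{proposition:moduli}
{\ }
\begin{enumerate}[ 1.]
\item $\oH_g(G)$ is a smooth Deligne--Mumford stack of finite type. The orbits of nodes of an admissible $G$-curve can be smoothed independently. The substack $\cH_g(G)$ is dense, and it is \'etale over $\cM_g$.

\medskip

\item If $G$ is a $p'$-group, then $\oH_g(G)$ is proper.

\medskip

\item $\cT_n(G)$ is smooth and proper over $\mbZ[1/|G|]$.
\end{enumerate}
\end{proposition}

In Part~1 only the orders of the stabilizers need to be prime to $p$. Indeed, the map $Y\to[Y/G]$ is \'etale, so the equivariant deformations of $Y$ are the same as the deformations of the tame orbifold curve $[Y/G]$.

\medskip

Let $V$ be a finite dimensional $kG$-module. In a family $f\colon\cY\to S$ of admissible $G$-curves, the relative Cartier operator is a map of vector bundles from $f_*\omega_{\cY/S}$ to its Frobenius pull-back, and it commutes with base change. Adding the equations of equivariance, we see that the spaces $B(Y,V)$ are the fiberwise kernels of a map of vector bundles. So $a(Y,V)$ is upper semicontinuous. A connected component $\cZ$ of $\oH_g(G)$ is irreducible, and we denote by $a(\cZ,V)$ the generic value of $a(Y,V)$ on it.

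\subsection{Attaching handles}

Let $y,y'$ be smooth points of an admissible $G$-curve $Y$ lying in different orbits. Identifying $\sigma y$ with $\sigma y'$ for all $\sigma\in G$, we obtain an admissible $G$-curve whose base has genus larger by one. We say that it is obtained from $Y$ by \emph{attaching a handle}. The triples $(Y,y,y')$ with $Y$ in a given component form an irreducible stack. Hence this operation defines a map on the sets of components,
$$
s\colon\pi_0\big(\oH_g(G)\big)\longrightarrow\pi_0\big(\oH_{g+1}(G)\big).
$$

\begin{definition}
Let $\gamma(G)$ be the smallest integer $h\ge 2$ such that, for all $g\ge h$, the map $s^{g-h}\colon\pi_0(\oH_h(G))\to\pi_0(\oH_g(G))$ is surjective. If there is no such integer, let $\gamma(G):=\infty$.
\end{definition}

For the trivial group $\gamma=2$, because $\overline{\cM}_g$ is irreducible~\cite{DM69}. For a finite group $N$ put $\lambda(N):=\lfloor\log_2|N|\rfloor$.

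\begin{lemma}\label{lemma:detaching}
Let $Y$ belong to a component $\cZ$ of $\oH_g(G)$, and let $N$ be a normal subgroup of~$G$. Suppose that the base of $Y$ has $j$ unramified nodes, $\lambda(N)\le j\le g-2$, such that $Y/N$ remains connected after normalizing the nodes above them. Then $\cZ$ is in the image of $s^{j-\lambda(N)}$.
\end{lemma}
\begin{proof}
Smoothing all the other nodes preserves the assumptions, so we can suppose that there are no other nodes. The normalization of $Y$ then has at most $|N|$ connected components. They have genus at least $2$, and $G$ permutes them transitively. We glue the $j$ orbits of nodes back one at a time. As long as the curve is disconnected, we can choose an orbit joining different components. By transitivity, gluing it replaces the number of components by a proper divisor. After at most $\lambda(N)$ steps we get a connected admissible $G$-curve, and $Y$ is obtained from it by attaching at least $j-\lambda(N)$ handles.
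\end{proof}

\subsection{The main result}

\begin{theorem}\label{theorem:main}
Let $G$ be a $p$-solvable group of $p$-length $l$, and let $m:=\lfloor\log_2|G|\rfloor$.
\begin{enumerate}[ 1.]
\item For every smooth curve $X$ of genus $g\ge 1$ we have
\begin{equation}\label{eq:main}
|\Hom(\pi_1(X),G)|\le|G|\sum_{\varphi\in\IBr(G)}\left(\frac{|G|^2}{\varphi(1)\,\Phi_\varphi(1)}\right)^{g-1}.
\end{equation}

\medskip

\item For a general curve of genus $g>2|G|(m+1)^{l+1}$, equality holds in~\eqref{eq:main}. If $G$ is solvable, it is enough to assume that $g>2(m+1)^{l+2}$.

\medskip

\item If the commutator subgroup of $G$ has a normal $p$-complement, for instance if $G$ is supersolvable or metabelian, then equality holds for a general curve of every genus $g\ge 2$.
\end{enumerate}
\end{theorem}

Part~1 follows from what we have already proved. By Proposition~\ref{proposition:curve type} and Theorem~\ref{theorem:hull}, the group $\pi_1(X)$ is a quotient of an ordinary quotient $\Pi'$ of $\hGamma$, and $|\Hom(\Pi',G)|=\nu_g(G)$ by Theorem~\ref{theorem:count}.

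\medskip

For the other two parts it suffices, again by Theorem~\ref{theorem:count}, to show that $\pi_1(X)$ is $G$-ordinary. In Part~3, let $G_1$ and $V$ be as in Definition~\ref{definition:curve type}. The commutator subgroup of $G_1$ has a normal $p$-complement, which is normal in $G_1$ and therefore commutes with $V$. So the commutator subgroup acts on the simple $G_1$-module $V$ through a normal $p$-subgroup, i.e. trivially. The composition factors of $V\otimes k$ are then characters of order prime to $p$. Nakajima~\cite{Nak83} proved that all cyclic \'etale covers of degree prime to $p$ of the generic curve are ordinary. Only finitely many degrees occur here, so Part~3 follows from Lemma~\ref{lemma:Artin-Schreier}.

\medskip

We prove Part~2 in three steps.

\subsubsection{Step 1 of the proof: duality and parity}

The second statement of the next lemma is a variant of Mumford's parity theorem for theta characteristics~\cite{Mum71}. We give a direct argument that also covers $p=2$.

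\begin{lemma}\label{lemma:parity}
Let $Y\to X$ be a connected \'etale Galois cover of a smooth curve, with group $G$, and let $V$ be a finite dimensional $kG$-module.
\begin{enumerate}[ 1.]
\item We have $a(Y,V)=a(Y,V^\vee)$.

\medskip

\item If $V$ carries a nondegenerate invariant alternating form, then $a(Y,V)$ is even.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X^{(i)}$ be the Frobenius twists of $X$, and let $F\colon X^{(i)}\to X^{(i+1)}$ be the relative Frobenius maps. Denote by $\cE_i$ the vector bundle on $X^{(i)}$ associated with the cover $Y^{(i)}$ and the module~$V$. These bundles have degree zero, and $\cE_i=F^*\cE_{i+1}$. Let $\cB:=F_*(d\cO_X)$ be the sheaf of locally exact differentials. By~\cite[Section~4]{Ray82}, it is a vector bundle of rank $p-1$ on $X^{(1)}$ with $\chi(\cB)=0$, and $(df,df')\mapsto C(f\,df')$ is a perfect pairing on $\cB$ with values in $\omega_{X^{(1)}}$. We have $B(Y,V^\vee)=H^0(\cB\otimes\cE_1)$.

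\medskip

{\it 1}. Since $\chi(\cB\otimes\cE_1)=0$, Serre duality gives $h^0(\cB\otimes\cE_1)=h^1(\cB\otimes\cE_1)=h^0(\cB\otimes\cE_1^\vee)$.

\medskip

{\it 2}. Saturating a Lagrangian subspace of the generic fiber, we get a Lagrangian subbundle $\cW_2\subset\cE_2$. Let $\cW:=F^*\cW_2\subset\cE_1$, so that $\cE_1/\cW=\cW^\vee$. Consider the connecting homomorphism
$$
\partial\colon H^0(\cB\otimes\cW^\vee)\longrightarrow H^1(\cB\otimes\cW)=H^0(\cB\otimes\cW^\vee)^\vee.
$$
We claim that it is alternating.

Choose Lagrangian complements to $\cW_2$ at the generic point and near every closed point $x$, the same for almost all $x$. In a rational frame of $\cW_2$, the local complement differs from the generic one by a symmetric matrix $(S_{x,ij})$ of rational functions on $X^{(2)}$. As functions on $X$, its entries are $p^2$-th powers. A section $\xi$ of $\cB\otimes\cW^\vee$ has components $df_i$, where the $f_i$ are rational functions on $X$. The relative Cartier operator preserves residues, so up to a sign
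$$
\langle\partial\xi,\xi\rangle=\sum_x\res_x\Bigg(\sum_{i<j}S_{x,ij}\,d(f_if_j)+\sum_iS_{x,ii}\,f_i\,df_i\Bigg).
$$
The terms with $i<j$ are exact. If $p$ is odd, so are the diagonal terms. If $p=2$, a diagonal term has the form $T^4f\,df$, and its image $T^2df$ under the Cartier operator is exact. In all cases the residues vanish, which proves the claim.

Thus $\rk\partial$ is even, and
$$
h^0(\cB\otimes\cE_1)=h^0(\cB\otimes\cW)+h^1(\cB\otimes\cW)-\rk\partial\equiv\chi(\cB\otimes\cW)\pmod 2.
$$
The number $\chi(\cB\otimes\cW)=(p-1)\deg\cW=p(p-1)\deg\cW_2$ is even.
\end{proof}

\subsubsection{Step 2 of the proof: a handle removes a locally exact differential}

In this step $G$ is an arbitrary finite group. We will use the first order expansion of a differential under the plumbing of a node, which is classical over $\mbC$~\cite[Chapter~III]{Fay73}.

\begin{proposition}\label{proposition:handle}
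For any component $\cZ$ of $\oH_g(G)$ and any nontrivial simple $kG$-module $V$ we have
$$
a(s\cZ,V)\le\max\big(a(\cZ,V)-1,\,0\big).
$$
\end{proposition}
\begin{proof}
Put $a:=a(\cZ,V)$ and choose a smooth $Y\in\cZ$ with $a(Y,V)=a$. Attaching a handle does not change $B(Y)$, so $a(s\cZ,V)\le a$ by semicontinuity. We can therefore assume that $a>0$.

\medskip

For $\omega\in B(Y,V)$ and $\omega'\in B(Y,V^\vee)$ consider the bidifferential on $Y\times Y$ given by
$$
\beta(y,y'):=\langle\omega(y),\omega'(y')\rangle+\langle\omega(y'),\omega'(y)\rangle.
$$
Let us show that $\beta\ne 0$ for some $\omega$ and $\omega'$. Suppose the contrary. By Lemma~\ref{lemma:parity}, both spaces have dimension $a$. Their nonzero elements are injective maps $\omega\colon V\to B(Y)$ and $\omega'\colon V^\vee\to B(Y)$. If $\{e_i\}$ and $\{e^i\}$ are dual bases, the vanishing of $\beta$ means that the tensor $\sum_i\omega(e_i)\otimes\omega'(e^i)$ changes sign when its two factors are exchanged. In particular, $\omega$ and $\omega'$ have the same image. This holds for all nonzero $\omega$, so $a=1$ by Schur's lemma. Moreover, the tensor defines a nondegenerate invariant form $b$ on $V^\vee\cong V$ with $b(v,w)=-b(w,v)$. For odd $p$ this form is alternating. For $p=2$, the vectors with $b(v,v)=0$ form a submodule of codimension at most~$1$, and a self-dual module of dimension $1$ is trivial, so $b$ is again alternating. By Lemma~\ref{lemma:parity} the number $a$ is even, a contradiction.

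\medskip

So we can choose $\omega,\omega'$ and two points $y,y'$ in different orbits with $\beta(y,y')\ne 0$. Let $u$ and $v$ be local coordinates at $y$ and $y'$. From now on, the values of differentials at these points are taken with respect to $du$ and $dv$. Let $Y^+$ be obtained by attaching a handle at $y,y'$. Consider the equivariant deformation of $Y^+$ over $k[t]/(t^2)$ that is trivial away from the nodes and is given by $uv=t$ at the node $y=y'$ and, in the translated coordinates, at its translates. By Proposition~\ref{proposition:moduli} it extends to a family over $k[[t]]$, whose generic fiber is smooth and lies in $s\cZ$.

Suppose that $a(s\cZ,V)=a$. The map of free $k[[t]]$-modules that defines the spaces $B(-,V)$ then has a kernel of rank $a$. This kernel is a direct summand, so its reduction modulo $t$ is the whole space $B(Y^+,V)=B(Y,V)$. Hence $\omega$ extends to an element of the kernel. Modulo $t^2$ and away from the nodes, the extension has the form $\omega+t\eta$. Here $\eta$ is an equivariant locally exact differential on $Y$ with values in $V^\vee$, regular outside the orbits of $y$ and $y'$. Near the node the extension is
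$$
\Bigg(c_0+\sum_{i\ge 1}c_iu^i+\sum_{i\ge 1}c_i'v^i\Bigg)\frac{du}{u},\qquad\frac{du}{u}=-\frac{dv}{v},
$$
where $c_0\equiv 0$, $c_1\equiv\omega(y)$ and $c_1'\equiv-\omega(y')$ modulo $t$. Substituting $v=t/u$ on one branch and $u=t/v$ on the other, we find
\begin{equation}\label{eq:poles}
\eta=\left(-\frac{\omega(y')}{u^2}+O(u^{-1})\right)du\quad\text{at $y$},\qquad\eta=\left(-\frac{\omega(y)}{v^2}+O(v^{-1})\right)dv\quad\text{at $y'$}.
\end{equation}

In the notation of Lemma~\ref{lemma:parity}, $\omega'$ is a section of $\cB\otimes\cE_1$. Lifting it to a rational section of $F_*\cO_X\otimes\cE_1$, we can write $\omega'=df$ for an equivariant rational function $f$ on $Y$ with values in $V$. The differential $\langle\eta,f\rangle$ is invariant and descends to $X$. Since $\eta$ is locally exact, its products with $p$-th powers have no residues. So, to compute the residue of $\langle\eta,f\rangle$ at a point, we can replace $f$ by a local primitive of $\omega'$ that is regular and vanishes at that point. By~\eqref{eq:poles}, the sum of the residues over $X$ equals
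$$
-\langle\omega(y'),\omega'(y)\rangle-\langle\omega(y),\omega'(y')\rangle=-\beta(y,y')\ne 0.
$$
This contradicts the residue theorem.
\end{proof}

\begin{corollary}\label{corollary:vanishing}
Let $r\ge 0$ and suppose that $g-1\ge(r+1)(\gamma(G)-1)$. Then, on a dense open substack of $\cH_g(G)$, we have $a(Y,V)=0$ for all $kG$-modules $V$ of dimension at most $r$.
\end{corollary}
\begin{proof}
It is enough to consider the finitely many simple modules $V$. For the trivial module, $B(Y,V)=B(Y/G)$. This space vanishes for a general base, because it vanishes for a rational nodal curve. Let $V$ be nontrivial, and write a component of $\oH_g(G)$ as $s^{g-h}\cZ$ with $h=\gamma(G)$. For a smooth $Y\in\cZ$, the Riemann--Roch theorem on $Y/G$ gives
$$
a(Y,V)\le\dim\Hom_G(V,H^0(Y,\omega_Y))=(h-1)\dim V\le g-h.
$$
Now apply Proposition~\ref{proposition:handle} $g-h$ times.
\end{proof}

\subsubsection{Step 3 of the proof: covers of large genus are obtained by attaching handles}

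It remains to bound $\gamma(G)$. The pigeonhole argument in the proof of Part~2 below is taken from~\cite[Section~6]{DT06}.

\begin{proposition}\label{proposition:stabilization}
Let $N$ be a nontrivial normal subgroup of a finite group $G$, let $Q:=G/N$, and suppose that $\gamma(Q)$ is finite.
\begin{enumerate}[ 1.]
\item If $N$ is a $p$-group, then $\gamma(G)-1\le(\lambda(N)+1)(\gamma(Q)-1)+\lambda(N)$.

\medskip

\item If $N$ is a $p'$-group, then $\gamma(G)\le\gamma(Q)+c(N)+\lambda(N)$, where $c(N):=\lambda(N)$ if $N$ is elementary abelian and $c(N):=|N|-1$ otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cZ$ be a component of $\oH_g(G)$. The map $\cH_g(G)\to\cH_g(Q)$, $Y\mapsto Y/N$, is \'etale, since both stacks are \'etale over $\cM_g$. So it sends $\cZ\cap\cH_g(G)$ onto a dense open substack of a component $\ocZ$ of $\oH_g(Q)$. Consequently, any $\oY\in\ocZ$ is the special fiber of a family $\ocY$ over $k[[t]]$ whose geometric generic fiber is $Y_*/N$ for some smooth $Y_*\in\cZ$. In each of the two cases we choose $\oY$ with a free action of $Q$, and show that $Y_*$ specializes to a curve $Y\in\cZ$ with $Y/N=\oY$.

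\medskip

{\it 1}. Let $h:=1+(\lambda(N)+1)(\gamma(Q)-1)$ and $g\ge h+\lambda(N)$. Write $\ocZ=s^{g-h}\ocZ_0$. The chief factors $V_i$ of $G$ below $N$ are $Q$-modules of dimension at most $\lambda(N)$. By Corollary~\ref{corollary:vanishing}, there is a smooth $\oY_0\in\ocZ_0$ with $a(\oY_0,V_i)=0$ for all $i$. Let $\oY$ be obtained from $\oY_0$ by attaching $g-h$ handles. Then also $a(\oY,V_i)=0$.

Denote by $X$ and $X_*$ the special fiber and the geometric generic fiber of $\ocY/Q$. The specialization map $\pi_1(X_*)\to\pi_1(\ocY/Q)=\pi_1(X)$ is surjective~\cite[Expos\'e~X]{SGA1}. By~\eqref{eq:p-lifts} and Lemma~\ref{lemma:Artin-Schreier}, the homomorphism $\pi_1(X)\to Q$ has exactly $|N|^g$ lifts to $G$, while $\pi_1(X_*)\to Q$ has at most $|N|^g$ lifts. So all the lifts of the second homomorphism factor through $\pi_1(X)$. In particular, $Y_*$ extends to an \'etale $G$-cover of $\ocY/Q$. Its special fiber $Y$ lies in $\cZ$ and satisfies $Y/N=\oY$.

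The normalization $\oY_0$ of $\oY$ is connected. By Lemma~\ref{lemma:detaching} with $j=g-h$, the component $\cZ$ comes from genus $h+\lambda(N)$, as required.

\medskip

{\it 2}. Let $h:=\gamma(Q)$, $c:=c(N)$, and suppose that $n:=g-h\ge c+\lambda(N)$. Write $\ocZ=s^n\ocZ_0$, and choose a smooth $\oY_0\in\ocZ_0$ and a point $y_0$ on it. For a stable one-pointed curve $T$ of genus~$n$, denote by $\oY(T)$ the admissible $Q$-curve obtained by attaching a copy of $T$ at every point of the orbit of $y_0$.

All these curves lie in $\ocZ$. To see this, blow up the orbit of $y_0$ in the special fiber of $\oY_0\times\Spec k[[t]]$, and take $2n$ sections through distinct general points of the exceptional curve over $y_0$. Gluing these sections and their translates in pairs, we get a family with generic fiber in $s^n\ocZ_0$ and special fiber $\oY(T_0)$, where $T_0$ is a rational curve with $n$ nodes. Since $\overline{\cM}_{n,1}$ is connected, the claim follows.

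Take $\oY:=\oY(T)$ with $T$ smooth. After a finite extension of $k[[t]]$, the curve $Y_*$ has a stable model $\cY$, and the action of $G$ extends to it. By Part~2 of Proposition~\ref{proposition:moduli}, the action of $N$ on $\cY$ is admissible. Then $\cY/N=\ocY$ by the uniqueness of stable models. As $Q$ acts freely on $\ocY$, all stabilizers in $G$ are contained in $N$. So the special fiber $Y$ of $\cY$ is an admissible $G$-curve lying in~$\cZ$.

The base of $Y$ is the union of $\oY_0/Q$ and $T$. Let $T'$ be a component of $Y$ over $T$, let $N'\subset N$ be its stabilizer, and choose a point of $T'$ above the node of the base. These data define a point of $\cT_n(N')$ over $k$. On its connected component, the stabilizer of the chosen point and the character by which it acts on the tangent line are constant. So we can replace $T'$ and its translates in $Y$ by any other member of this component and its translates, and the result stays in $\cZ$.

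We claim that the component has a member whose base has $j:=n-c$ unramified nodes and remains connected when they are normalized. Granting this, Lemma~\ref{lemma:detaching} applies to the resulting $G$-curve and shows that $\cZ$ comes from genus $h+c+\lambda(N)$.

\medskip

To prove the claim, recall that $\cT_n(N')$ is smooth and proper over $\mbZ[1/|N'|]$. Hence its geometric components in characteristic $p$ are in bijection with those in characteristic zero~\cite[Theorem~4.17]{DM69}. Under specialization the nodes persist with the same stabilizers, and the normalization along them stays connected. So it is enough to work over $\mbC$. There we need $j$ disjoint simple closed curves on the punctured surface that have trivial monodromy and connected complement, since pinching them gives the required nodes. Cutting along one curve at a time, we reduce to the following statement: \emph{on a connected oriented surface of genus $n'>c$ with boundary, every $N$-cover is trivial over some nonseparating simple closed curve}.

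If $N$ is elementary abelian, its rank is less than $2n'$. So the monodromy kills a primitive vector in the first homology group $\mbZ^{2n'}$ of a subsurface of genus $n'$ with one boundary component. Such a vector is the class of a nonseparating simple closed curve. In the other case $n'\ge|N|$. View the surface as two spheres joined by $n'+1$ tubes, with some discs removed. Join a point of the first sphere to a point of the second by $n'+1$ arcs with disjoint interiors, one through each tube. The parallel transport along an arc takes at most $|N|$ values, so two arcs have the same transport. Their union is the required curve.
\end{proof}

\bigskip

We can now finish the proof of Theorem~\ref{theorem:main}. Choose a series of normal subgroups of $G$ in which $l$ factors are $p$-groups and the other factors are chief factors of order prime to $p$. The sum of the numbers $\lambda(N)$ over all the factors $N$ is at most $m$. The sum of the numbers $c(N)$ over the $p'$-factors is at most $|G|-1$, and it is at most $m$ if $G$ is solvable. Starting from the trivial group and applying Proposition~\ref{proposition:stabilization} along the series, we obtain
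$$
\gamma(G)-1\le
\begin{cases}
(m+1)^l(|G|+m)\le 2|G|(m+1)^l,&\text{in general},\\
(m+1)^l(2m+1)\le 2(m+1)^{l+1},&\text{if $G$ is solvable}.
\end{cases}
$$
The same numbers bound $\gamma(U)-1$ for every subquotient $U$ of $G$. So the assumption on $g$ gives $g-1\ge(m+1)(\gamma(U)-1)$ for all such $U$.

By Corollary~\ref{corollary:vanishing}, the locus in $\cH_g(U)$ where $a(Y,V)\ne 0$ for some module $V$ of dimension at most $m$ has dimension less than $3g-3$. A general curve $X$ avoids the images in $\cM_g$ of these finitely many loci. The modules in the definition of a $G$-ordinary quotient have dimension at most $m$, and $\pi_1(X)$ acts on them through subquotients of $G$. Hence $\pi_1(X)$ is $G$-ordinary by Lemma~\ref{lemma:Artin-Schreier}, and Theorem~\ref{theorem:count} gives the equality in~\eqref{eq:main}.\qed

\subsection{Connected covers}

Denote by $\mu(U,G)$ the M\"obius function of the lattice of subgroups of $G$.

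\begin{corollary}
Let $G$ be a $p$-solvable group.
\begin{enumerate}[ 1.]
\item For every smooth curve $X$ of genus $g\ge 1$, the number of surjections $\pi_1(X)\to G$ is at most $\sum_{U\le G}\mu(U,G)\,\nu_g(U)$. Equality holds in the situations of Parts~2 and~3 of Theorem~\ref{theorem:main}.

\medskip

\item As $g\to\infty$, the ratio of the number of surjections for a general curve to the number of surjections $\Gamma\to G$ is asymptotic to $|G^{\ab}|_p^{-1}\,|G|_p^{1-g}$.
\end{enumerate}
\end{corollary}
\begin{proof}
{\it 1}. Let $\Pi'$ be an ordinary quotient of $\hGamma$ dominating $\pi_1(X)$. By Theorem~\ref{theorem:count} and M\"obius inversion, the sum is the number of surjections $\Pi'\to G$. We have $\Hom(\pi_1(X),G)\subset\Hom(\Pi',G)$, and the two sets coincide when~\eqref{eq:main} is an equality.

\medskip

{\it 2}. By~\eqref{eq:Fong}, the leading terms of the sum come from $U=G$ and from the $|G^{\ab}|_{p'}$ Brauer characters of degree $1$. Their contribution is $|G|\,|G^{\ab}|_{p'}\,(|G|\,|G|_{p'})^{g-1}$. In the same way, \eqref{eq:classical} gives the leading term $|G|\,|G^{\ab}|\,|G|^{2g-2}$ for $\Gamma$.
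\end{proof}

\begin{remark}\label{remark:Raynaud}
For every $p$ and $g\ge 2$ there is a $p$-solvable group for which the inequality~\eqref{eq:main} is strict for all curves of genus $g$. Indeed, by~\cite{Ray00} the geometric generic curve $X$ has a connected \'etale Galois cover $Y$ with $B(Y)\ne 0$ whose group $Q$ is a $p'$-group. Choose an $\mbF_pQ$-module $V$ with $a(Y,V)>0$, and let $G:=V\rtimes Q$. Then~\eqref{eq:p-lifts} and Lemma~\ref{lemma:Artin-Schreier} give
$$
|\Hom(\pi_1(X),G)|<|V|^g\,|\Hom(\Gamma,Q)|=\nu_g(G).
$$
The fundamental group of any other curve of genus $g$ is a quotient of $\pi_1(X)$.
\end{remark}

\bigskip

\end{document}
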